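\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\hW}{\widehat{W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\life}{life}

\title{Friedman's Theorem for random Steiner complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the spectral edges of a random Steiner complex, the $d$-dimensional analogue of a union of $k$ random perfect matchings. For every $d\ge2$ and $k>16d^3$, the nontrivial spectrum of its Laplacian converges to the interval with endpoints $(\sqrt{k-1}\pm\sqrt d)^2$. This is the $d$-dimensional form of Alon's Conjecture. It holds for uniformly random Steiner systems, and even for random relabelings of arbitrary fixed ones. When repeated blocks are counted with multiplicity, we show that the statement fails for $d<k\le d^3$. The proof is built on the nomadic walks of Mohanty, O'Donnell, and Paredes.
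\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the spectral gap of sparse random simplicial complexes. For graphs the answer is known. Friedman~\cite{Fri08}, proving a conjecture of Alon~\cite{Alo86}, showed that with high probability (whp) the nontrivial Laplacian eigenvalues of a union of $k$ random perfect matchings lie within $o(1)$ of $[k-2\sqrt{k-1},\,k+2\sqrt{k-1}]$. This interval is the spectrum of the infinite $k$-regular tree.

In dimension $d$, perfect matchings are replaced by \emph{Steiner systems}: families of $(d+1)$-subsets of $[n]$, called blocks, that cover every $d$-subset exactly once. By Keevash's theorem~\cite{Kee14}, these exist for all large $n$ meeting the obvious divisibility conditions. Take the union of $k$ independent random Steiner systems, together with all sets of size at most $d$. The result is a \emph{random Steiner complex}. Lubotzky, Luria, and Rosenthal~\cite{LLR19} introduced this model, following the Latin square model of~\cite{LM15}, to construct coboundary expanders in which each $(d-1)$-dimensional face has bounded degree.

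\paragraph{Alon's Conjecture in higher dimensions.}
Rosenthal and Tenenbaum~\cite{RT23} proved that random Steiner complexes converge locally to the $k$-regular \emph{arboreal complex}, the $d$-dimensional version of the regular tree. For $k>d$, the Laplacian of that complex has spectrum
\[
\calI_{d,k}=\Bigl[(\sqrt{k-1}-\sqrt d)^2,\ (\sqrt{k-1}+\sqrt d)^2\Bigr];
\]
see~\cite{PR17,Ros14}. Hence most eigenvalues of a random Steiner complex lie near $\calI_{d,k}$. The analogue of Alon's Conjecture is that \emph{all} the nontrivial ones do. We know of no pair $d\ge2$, $k>d+1$ for which this was previously proved.

\paragraph{Prior work.}
The standard tool for extreme eigenvalues of complexes is Garland's method~\cite{Gar73,GW16}, which reduces the question to the links. In a random Steiner complex the relevant links are unions of random matchings. So for $k$ large in terms of $d$, Friedman's Theorem confines the nontrivial eigenvalues to about $k\pm2d\sqrt{k-1}$; this is the approach of~\cite{RT23}. That interval is wider than $\calI_{d,k}$ by a factor of $\sqrt d$.

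The same factor is lost when Garland's method is applied to the Linial--Meshulam model, in which blocks are independent. There it was recovered by Knowles and Rosenthal~\cite{KR17}, and in a sparser range by Leibzirer and Rosenthal~\cite{LR22}. Both works use independence, and both need the degree to grow at least logarithmically in $n$.

\subsection{Our results}

Two of the $k$ systems may share a block. One can keep such blocks with multiplicity, which makes the complex exactly $k$-regular, or count them once, which makes it a genuine simplicial complex. Our main theorem covers both conventions. The Laplacian and its nontrivial spectrum are defined in Section~\ref{sec:complexes}.

\begin{theorem}\label{thm:main}
Fix $d\ge2$, $k>16d^3$, and $\eps>0$. Take any $k$ Steiner systems on $[n]$, relabel them by independent uniformly random permutations, and let $X$ be their union, under either convention. With probability $1-o_n(1)$, the nontrivial spectrum of the Laplacian of $X$ is within Hausdorff distance $\eps$ of $\calI_{d,k}$. The $o_n(1)$ is uniform over the choice of systems.
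\end{theorem}

By conditioning, the theorem applies to independent Steiner systems drawn from any distributions that are invariant under relabeling. In particular it applies to uniformly random Steiner systems.

In contrast with the graph case, a lower bound on $k$ growing with $d$ is necessary when multiplicities are kept.

\begin{theorem}\label{thm:outlier}
Let $d\ge2$ and $d<k\le d^3$, and keep multiplicities. For every $\eps>0$, with probability bounded away from $0$, the Laplacian of $X$ has an eigenvalue within $\eps$ of
\[
k+d-1+d^2+\frac{k-1}{d}.
\]
This number is strictly larger than the right endpoint of $\calI_{d,k}$.
\end{theorem}

Thus, with multiplicities, the degree from which Alon's Conjecture holds is determined to within a factor of $16$. We do not decide the range $d^3<k\le16d^3$. When repeated blocks are counted once, we do not decide the range $k\le16d^3$.

\subsection{Sketch of our techniques}

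Our starting point is an idea of Mohanty, O'Donnell, and Paredes~\cite{MOP20}. They studied graphs glued together from signed ``atoms'' with two eigenvalues. They showed that the spectrum of such a graph is governed by \emph{nomadic} walks, which never take two consecutive steps in one atom. The Laplacian of a complex has exactly this form. Each block contributes a signed complete graph on its $d+1$ faces, with eigenvalues $d$ and $-1$. For $d=2$, a nomadic walk is a strip of triangles in which consecutive triangles come from different systems. Writing $D=d(k-1)$ for the growth rate of these walks, we prove the following.

\begin{theorem}[informal; see Theorem~\ref{thm:nomadic}]
On the space of cycles, the signed count of nomadic walks of length $\ell=\Theta(\log n)$ has operator norm at most $n^{o(1)}D^{\ell/2}$ whp.
\end{theorem}

The probabilistic part of~\cite{MOP20} uses a random lift with independent random signs, and we have neither. What replaces them is a second feature of nomadic walks. When a step in one system brings in a new vertex, the next step contains that vertex and uses a \emph{different} system. That system has not looked at the vertex yet, so the relabeling alone makes its next block unpredictable. Three difficulties remain.

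First, there are about $n^d$ starting points, so some neighborhoods contain as many as $d$ coincidences. This is the source of Theorem~\ref{thm:outlier}. We show that at most $2d$ directions out of any face lead to a coincidence. For large $k$, this lets us discard all walks that revisit a vertex.

Second, without random signs, a block that is used only once need not cancel. We obtain cancellation when two of its vertices lie in no other block that the walk takes from the same system. Walks that avoid this situation have growth rate $O(d^2)$, independently of $k$.

Third, a Steiner system may have algebraic structure. In the system $\{x+y+z+w=0\}$ on $\mathbb F_2^s$, the blocks $abcd$ and $cdef$ force the block $abef$. So extra blocks can come at no cost in probability, and the usual excess count in the Trace Method is not valid. We replace it by a count that depends on an ordering of the vertices, and we compare several orderings.

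\subsection{Relationship to other proofs of Friedman's Theorem}

Restricting to self-avoiding walks and undoing the centering by a telescoping sum are techniques of Massouli\'e~\cite{Mas14} and Bordenave~\cite{Bor20}. The linkages of Section~\ref{sec:trace}, and their encoding by fresh and stale steps, follow~\cite{Bor20,MOP20}. The need to isolate small dense subgraphs goes back to Friedman's tangles.

Our results do not appear to follow from strong convergence of random permutations~\cite{BC19,CGTV24,Cas24}. Those theorems concern polynomials in representations of the permutations. Here the permutations conjugate deterministic matrices of growing size. Moreover, expected traces depend on the numbers of small configurations in the chosen systems, so they are not fixed rational functions of $n$, as the method of~\cite{CGTV24} requires.

\section{Preliminaries}

Throughout, $d\ge2$ and $k$ are constants, and $n\to\infty$ along values for which Steiner systems exist. We put
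\[
D=d(k-1),\qquad p=\frac1{n-d},\qquad \ell=\lfloor\kappa\log n\rfloor,\qquad \kappa=\frac1{120\,d\log(2kd)},
\]
so that $(2kd)^{12d\ell}\le n^{1/10}$. Outside Section~\ref{sec:outlier} we assume $k>16d^3$, which is the same as $\sqrt D\ge4d^2$. We often use that the norm of a matrix is at most the geometric mean of its largest absolute row sum and its largest absolute column sum.

\subsection{Steiner complexes and their Laplacians}\label{sec:complexes}

A \emph{face} is a $d$-subset of $[n]$, and a \emph{block} is a $(d+1)$-subset. Let $\calF$ be the set of faces. The boundary of a block $\tau=\{v_0<\dots<v_d\}$ is $\partial\tau=\sum_a(-1)^ae_{\tau-v_a}\in\R^{\calF}$. The \emph{(upper) Laplacian} of a multiset $X$ of blocks is
\[
\Delta(X)=\sum_{\tau\in X}\partial\tau\,\partial\tau^\top .
\]
Let $Z\subseteq\R^\calF$ be the space of cycles, which is the span of all the $\partial\tau$. Every Laplacian preserves $Z$ and vanishes on $Z^\perp$. Its \emph{nontrivial spectrum} is its spectrum on $Z$. We use two standard facts (see, e.g.,~\cite{GW16}): $\dim Z^\perp=\binom{n-1}{d-1}=\frac dn|\calF|$, and the Laplacian of the set of all blocks is $n$ times the projection onto $Z$.

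\begin{definition}[Random Steiner complexes]
Let $S_1^0,\dots,S_k^0$ be Steiner systems, let $\pi_1,\dots,\pi_k$ be independent uniform permutations of $[n]$, and put $S_i=\pi_i(S_i^0)$. We call $i$ a \emph{color}, and $\pi_i^{-1}(v)$ the \emph{$i$-label} of the vertex $v$. A block is \emph{repeated} if it belongs to two of the $S_i$. Depending on the convention, let $S_i'=S_i$ or $S_i'=S_i\setminus\bigcup_{j<i}S_j$, and let $X$ be the multiset union of the $S_i'$. Put
\[
A_i=\Delta(S_i')-\Id,\qquad A=\sum_iA_i=\Delta(X)-k\,\Id .
\]
\end{definition}

The boundaries of the blocks in $S_i'$ have disjoint supports and squared norm $d+1$. This gives the two-eigenvalue relation
\begin{equation}\label{eq:quadratic}
A_i^2=(d-1)A_i+d\,\Id .
\end{equation}
Each block lies in $S_i$ with probability $p$. Hence $\bar A:=\E\,\Delta(S_i)-\Id$ has zero diagonal, and
\begin{equation}\label{eq:mean}
\bar A=dp\cdot\Id\ \text{ on }Z,\qquad \bar A=-\Id\ \text{ on }Z^\perp .
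\end{equation}

\subsection{Nomadic walks, and three walk matrices}

\begin{definition}[Steps and walks]
A \emph{step} is a triple $s=(\sigma,i,\sigma')$, where $i$ is a color and $\sigma,\sigma'$ are faces whose union $\tau$ is a block. The step \emph{contains} the vertices of $\tau$. It \emph{adds} the vertex in $\sigma'\setminus\sigma$ and \emph{drops} the vertex in $\sigma\setminus\sigma'$. Its sign is $\partial\tau(\sigma)\,\partial\tau(\sigma')$. It is \emph{present} if $\tau\in S_i$, and $\one_s$ is the indicator of this event.

A \emph{walk} is a sequence of steps, each starting where the previous one ended. Its sign is the product of the signs of its steps. A walk is \emph{nomadic} if consecutive steps have different colors. A nomadic walk of length $t$ is \emph{simple} if it touches $t+d$ distinct vertices, that is, if it never adds a vertex it has already touched.
\end{definition}

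Reversals and subwalks of simple walks are simple. From any face $\sigma$ there are $kd$ present steps and $kd(n-d)$ steps in all, so
\begin{equation}\label{eq:total}
\sum_{s\text{ starting at }\sigma}(\one_s+p)=2kd .
\end{equation}
It is convenient to store the current face in $d$ slots, with each added vertex taking the slot of the dropped one. A \emph{pattern} is a sequence of (color, slot) pairs in which consecutive colors differ. There are at most $2D^t$ patterns of length $t$. Once the initial face has been placed in the slots, each pattern is followed by exactly one present walk.

To describe the entries of $A_i$ under both conventions, we allow loops. A \emph{move of $X$} of color $i$ from $\sigma$ is a step whose block lies in $S_i'$. If no block of $S_i'$ contains $\sigma$, the only such move is the \emph{loop} $(\sigma,i,\sigma)$, with sign $-1$. Then $A_i(\sigma,\sigma')$ is the sign of $(\sigma,i,\sigma')$ if this is a move, and is $0$ otherwise. A \emph{walk in $X$} is a sequence of moves.

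\begin{definition}[Walk matrices]
For $c\in\{0,1,\dots,k\}$ and $t\ge1$, we define three matrices. In each, the $(\sigma,\sigma')$ entry is a sum over walks $\gamma$ of length $t$ from $\sigma$ to $\sigma'$.
\begin{itemize}
\item $N_t^c$ sums $\sgn(\gamma)$ over nomadic walks in $X$ whose first color is not $c$.
\item $W_t^c$ sums $\sgn(\gamma)\prod_{s\in\gamma}\one_s$ over simple walks whose first color is not $c$.
\item $\hW_t^c$ sums $\sgn(\gamma)\prod_{s\in\gamma}(\one_s-p)$ over simple walks whose last color is not $c$.
\end{itemize}
For $t=0$ all three are $\Id$. The value $c=0$ imposes no restriction, and we then omit it.
\end{definition}

Each $N_t^c$ is a sum of products of the $A_i$, so it preserves $Z$. Call a walk \emph{clean} if it is simple, present, and uses no repeated block. Clean walks are walks in $X$ under both conventions.

\begin{fact}\label{fact:convert}
Suppose a clean walk $\alpha$, possibly of length $0$, extends to an unclean nomadic walk in $X$ of length $t$, and the first new move has color $j$. Then $\alpha$ extends to a present, nomadic, non-simple walk of length at most $t+1$ whose first new step has color $j$.
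\end{fact}
\begin{proof}
Stop at the first move that makes the walk unclean. If this move is neither a loop nor a step in a repeated block, we are done. Otherwise let $i$ be its color. Its starting face lies in a block $\tau\in S_i\cap S_{i'}$ for some $i'\ne i$. Replace the move by a step in $\tau$ of color $i$, followed by a step in $\tau$ of color $i'$. The second step adds the vertex that the first one dropped.
\end{proof}

\subsection{Revealing blocks one at a time}

\begin{lemma}\label{lem:reveal}
Condition on the presence of some colored blocks, spanning $o(n)$ vertices. Suppose $\tau$ has a vertex $w$ that lies in none of these blocks of color $i$. Then the conditional probability that $\tau\in S_i$ is at most $2/n$, for large $n$.
\end{lemma}
\begin{proof}
Condition further on the other permutations, and on the $i$-labels of $\tau-w$ and of the given blocks of color $i$. This determines the event we conditioned on. The $i$-label of $w$ is now uniform among $n-o(n)$ values, and at most one of them completes $\tau-w$ to a block of $S_i$.
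\end{proof}

We will apply this to explorations that make $O(\ell)$ \emph{queries}. A query names a face and a color $i$, and reveals the block of $S_i$ through that face. It is \emph{blind} if the face has a vertex lying in no previously revealed block of color $i$. It is a \emph{hit} if the vertex completing the block has been seen before. By Lemma~\ref{lem:reveal},
\begin{equation}\label{eq:hit}
\Pr[\text{a blind query is a hit}\mid\text{the past}]=O(\ell/n).
\end{equation}
When we follow a pattern and a query is not a hit, the next query is blind. Indeed, the vertex just added lies in only one revealed block, and the next color is different.

\section{Connecting nomadic walks and the Laplacian spectrum}

We recall the nomadic polynomials of~\cite[Section~3]{MOP20}, specialized to the eigenvalues $d$ and $-1$:
\[
\Phi_0=1,\qquad \Phi_1=x,\qquad \Phi_2=x^2-(d-1)x-dk,\qquad \Phi_{t+1}=(x-d+1)\Phi_t-D\Phi_{t-1}\quad(t\ge2).
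\]

\begin{lemma}\label{lem:poly}
We have $N_t=\Phi_t(A)$. If $x=d-1+\mu+\mu'$ with $\mu\mu'=D$ and $\mu\ne\mu'$, then for $t\ge1$,
\begin{equation}\label{eq:closed}
\Phi_t(x)=\frac{\mu^{t-1}(\mu+d)(\mu-1)-\mu'^{\,t-1}(\mu'+d)(\mu'-1)}{\mu-\mu'} .
\end{equation}
\end{lemma}
\begin{proof}
The matrix $N_t$ is the sum of the words $A_{i_1}\cdots A_{i_t}$ in which consecutive indices differ. In $AN_t$, the words whose first two indices differ sum to $N_{t+1}$. By~\eqref{eq:quadratic}, the others sum to $(d-1)N_t+DN_{t-1}$ if $t\ge2$, and to $(d-1)N_1+dk\,\Id$ if $t=1$. The right side of~\eqref{eq:closed} satisfies the recurrence and agrees with $\Phi_t$ for $t=1,2$.
\end{proof}

Note that $\calI_{d,k}=k+[d-1-2\sqrt D,\ d-1+2\sqrt D]$.

\begin{lemma}\label{lem:confine}
For every $\eps>0$ there is $\eta>0$ such that the following holds for large $n$. If $N_\ell$ has norm at most $n^\eta D^{\ell/2}$ on $Z$, then every nontrivial eigenvalue of $\Delta(X)$ is within $\eps$ of $\calI_{d,k}$.
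\end{lemma}
\begin{proof}
Suppose $A$ has an eigenvalue $x$ on $Z$ with $|x-(d-1)|>2\sqrt D+\eps$. We can take $\mu,\mu'$ real, with $|\mu|\ge(1+\delta)\sqrt D$ and $|\mu'|\le\sqrt D$, where $\delta=\delta(\eps)>0$. Since $|x|\le kd$, the number $\mu$ is bounded. Since $\sqrt D>d+1$, we have $|(\mu+d)(\mu-1)|\ge1$. So~\eqref{eq:closed} gives $|\Phi_\ell(x)|=\Omega((1+\delta)^\ell D^{\ell/2})$. This contradicts the hypothesis if $\eta<\kappa\log(1+\delta)$.
\end{proof}

The other half of Theorem~\ref{thm:main} is a consequence of local convergence, as in~\cite{RT23}. We give a short proof for our model.

\begin{lemma}\label{lem:bulk}
For every $\eps>0$, whp every point of $\calI_{d,k}$ is within $\eps$ of a nontrivial eigenvalue of $\Delta(X)$.
\end{lemma}
\begin{proof}
Fix $t\ge1$. A closed walk of length $t$ is unclean. By Fact~\ref{fact:convert} and~\eqref{eq:hit}, a given face starts an unclean nomadic walk of length $t$ with probability $o(1)$. Hence $|\calF|^{-1}\tr\Phi_t(A)\to0$ in probability.

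So the empirical spectral distribution of $A$ converges to the compactly supported probability measure under which every $\Phi_t$ with $t\ge1$ has mean $0$. By the recurrence, this is the spectral measure of the Jacobi matrix with diagonal $(0,d-1,d-1,\dots)$ and off-diagonal $(\sqrt{dk},\sqrt D,\sqrt D,\dots)$. That matrix is a finite-rank perturbation of a constant Jacobi matrix. By Weyl's theorem, the support of the measure contains $[d-1-2\sqrt D,\ d-1+2\sqrt D]$. Finally, the trivial eigenvalues make up only a $d/n$ fraction of the spectrum.
\end{proof}

\section{Getting rid of walks that revisit a vertex}

The goal of this section is the following.

\begin{proposition}\label{prop:unclean}
Whp, $\|N_t^c-W_t^c\|=O(\ell^4)\,D^{t/2}$ for all $t\le\ell$ and all $c$.
\end{proposition}

We first show that few directions lead to an unclean walk.

\begin{lemma}\label{lem:exits}
Whp the following holds, under both conventions, for every clean walk $\alpha$ (including those of length $0$). At most $2d$ colors occur as the first new color of an unclean nomadic extension of $\alpha$ in $X$ of total length at most $3\ell$.
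\end{lemma}
\begin{proof}
Suppose not. By Fact~\ref{fact:convert}, some $\alpha$ has $2d+1$ present, nomadic, non-simple extensions, of length at most $3\ell+1$ and with distinct first new colors. Call these the \emph{branches}. There are at most $n^d(2kd)^{(2d+2)(3\ell+1)}\le n^{d+1/10}$ choices for the initial face and the $2d+2$ patterns. Fix one choice and explore as follows.
\begin{enumerate}
\item Follow the pattern of $\alpha$, and abort if there is a hit.
\item Query the first block of every branch.
\item Go through the branches in turn. Skip a branch if its first query was a hit, or if the vertex it first added has since been the target of a hit. Otherwise follow it until its first hit, or until its pattern ends.
\end{enumerate}

All these queries are blind. In stage~2, the colors differ from each other and from the last color of $\alpha$, and the last vertex added by $\alpha$ lies in no other block of $\alpha$. (If $\alpha$ has length $0$, no block of the queried color has been revealed.) In stage~3, the first vertex of a branch that is not skipped lies in only one revealed block.

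If all branches are non-simple, then each either makes a hit or has its first vertex hit. A hit accounts for at most two branches, so there are at least $d+1$ hits. By~\eqref{eq:hit} this has probability $O(\ell^2/n)^{d+1}$, and the union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unclean}]
Let $U_t(\sigma,\sigma')$ count the unclean nomadic walks in $X$ of length $t$ from $\sigma$ to $\sigma'$. Clean walks contribute equally to $N_t^c$ and $W_t^c$. So $|N_t^c-W_t^c|$ is entrywise at most the sum of $U_t$ and the corresponding matrix for the convention $S_i'=S_i$. It therefore suffices to bound $\|U_t\|$ under either convention. Assume the conclusion of Lemma~\ref{lem:exits}. It leaves at most $K=2d^2\le\sqrt D$ choices for the first new move.

A \emph{defect} is an unclean nomadic walk in $X$ whose proper subwalks are all clean. Call a pair $(\sigma,j)$ \emph{active} if a defect of length at most $\ell$ starts at $\sigma$ with color $j$. Define two families of matrices.
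\begin{itemize}
\item For active $(\sigma,j)$, let $P_a(\sigma_0,(\sigma,j))$ count the nomadic walks in $X$ of length $a$ from $\sigma_0$ to $\sigma$ whose last color, if any, is not $j$.
\item Let $M_h((\sigma,j),(\sigma',j'))$ count the nomadic walks in $X$ of length $h$ from $\sigma$ to $\sigma'$ that have first color $j$ and last color $j'$, and that begin and end with a defect.
\end{itemize}
Cut an unclean walk at the start of its first defect and at the end of its last. This shows that, entrywise,
\[
U_t\le\sum_{a+h+a'=t}P_aM_hP_{a'}^\top .
\]

\emph{The middle factor.} To bound a row sum of $M_h$, fix the time at which the final defect starts. Each earlier move begins an unclean walk, so it has at most $K$ choices. Each move of the final defect extends a clean initial part of that defect towards an unclean walk, so it too has at most $K$ choices. The row sums are thus at most $hK^h$. By reversal, so are the column sums. Hence $\|M_h\|\le\ell D^{h/2}$.

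\emph{The outer factors.} The row sum of $P_a^\top P_a$ at $(\sigma,j)$ counts pairs of walks $\alpha,\alpha'$ with a common start, where $\alpha$ ends at $\sigma$ and $\alpha'$ ends at an active pair $(\sigma',j')$. Suppose they agree in exactly their first $a-u$ moves. Run the last $u$ moves of $\alpha$ backwards and then the last $u$ moves of $\alpha'$ forwards. This gives a walk from $\sigma$ to $\sigma'$.

If the two moves at the junction have different colors, this walk is nomadic and can be continued nomadically by a defect. Each of its moves then begins an unclean walk of length at most $3\ell$, so there are at most $K^{2u}$ choices. If the two moves have the same color, they are steps in the same block, and we merge them into one step. The same reasoning gives at most $dK^{2u-1}\le K^{2u}$ choices. The common part of $\alpha$ and $\alpha'$ has at most $2D^{a-u}$ choices, and $j'$ has at most $k$. Since $K^2\le D$, we get $\|P_a\|^2\le4k(a+1)D^a$.

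Summing over the $O(\ell^2)$ triples $(a,h,a')$ gives $\|U_t\|=O(\ell^4)D^{t/2}$.
\end{proof}

\section{The Trace Method for relabeled Steiner systems}\label{sec:trace}

\begin{theorem}\label{thm:centered}
For every $\eta>0$, whp $\|\hW_t^c\|\le n^\eta D^{t/2}$ for all $t\le\ell$ and all $c$.
\end{theorem}

\subsection{Setup}

Fix a constant integer $m>(d+1)/\eta$. Let $1\le t\le\ell$ and $L=2mt$. In this section, constants in $O(\cdot)$ may depend on $d$, $k$, and $m$. Since $L=O(\log n)$, there is a constant integer $\Gamma$ with $(L+1)(32k^2d^2)^L\le n^\Gamma$. We fix three more constants:
\[
q=2\Gamma+2,\qquad \chi=\Gamma+1,\qquad b=2^d(d+\chi).
\]

\begin{definition}[Linkages]
A \emph{linkage} is a closed walk of length $L$ formed by concatenating $2m$ simple walks of length $t$, called its \emph{segments}. Its steps need not be present. Steps taken at different times are regarded as different steps.
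\end{definition}

Expanding the trace gives
\begin{equation}\label{eq:trace}
\E\|\hW_t^c\|^{2m}\le\E\tr\bigl((\hW_t^c\hW_t^{c\top})^m\bigr)\le\sum_{\text{linkages }\gamma}\Bigl|\E\prod_{s\in\gamma}(\one_s-p)\Bigr| .
\end{equation}
We will show that the right side is at most $n^d\ell^{O(1)}D^{L/2}$. Theorem~\ref{thm:centered} then follows from Markov's inequality and a union bound over $t$ and $c$.

\subsection{Canceling isolated steps}

\begin{definition}[Isolated steps]
A step of a linkage is \emph{isolated} if two of its vertices are contained in no other step of the same color.
\end{definition}

\begin{lemma}\label{lem:isolated}
Linkages with at least $q$ isolated steps contribute at most $n^d$ to~\eqref{eq:trace}.
\end{lemma}
\begin{proof}
Fix such a linkage and a set $Q$ of $q$ isolated steps. For each step in $Q$, fix two vertices as in the definition, and call them \emph{private} for its color. For every color $i$, condition on the $i$-labels of all vertices of the linkage that are not private for $i$. This determines $\one_s$ for all $s\notin Q$.

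Consider a color $i$ with $q_i$ steps in $Q$. Its $2q_i$ private vertices receive a uniformly random tuple of distinct labels from a set $Y$ of size $n-O(L)$. For such a step $s$, the labels of its other $d-1$ vertices are fixed. The pairs that complete them to a block of $S_i^0$ form a perfect matching of the other $n-d+1$ labels. For $y,y'\in Y$, let $h_s(y,y')$ be the indicator that $\{y,y'\}$ is in this matching, minus $p$. Then
\[
|h_s|\le1,\qquad \sum_{y'\in Y}|h_s(y,y')|\le3,\qquad \sum_{y,y'\in Y}h_s(y,y')=O(L),\qquad \sum_{y\in Y}h_s(y,y)=O(1).
\]

We need the sum of $\prod_sh_s$ over tuples of distinct labels. By M\"obius inversion over partitions of the $2q_i$ positions, this is a linear combination of $O(1)$ sums, with coefficients $O(1)$. In each sum, the labels are required only to be constant on the parts of a partition. View the parts as the vertices of a multigraph with one edge for each $s$. The sum factors over its connected components. A component with one edge contributes $O(L)$. A component with $e\ge2$ edges contributes at most $3^en\le(3\sqrt n)^e$, by summing along a spanning tree. So the total is $O((L\sqrt n)^{q_i})$.

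There are $(1-o(1))n^{2q_i}$ tuples, and different colors are independent. Hence
\[
\Bigl|\E\prod_{s\in\gamma}(\one_s-p)\Bigr|\le O\bigl((L/\sqrt n)^q\bigr)\cdot p^q\,\E\prod_{s\notin Q}(\one_s+p).
\]
Now sum over the at most $L^q$ choices of times for $Q$, and over all walks using~\eqref{eq:total}. The result is $O(L^{2q})\,n^{d-q/2}(2kd)^L\le n^{d+\Gamma-q/2+o(1)}\le n^d$.
\end{proof}

For the remaining linkages we use no cancellation. We bound $|\one_s-p|$ by $\one_s+p$ and expand the product. A \emph{marked linkage} is a linkage in which each step is marked either \emph{real}, with weight $\one_s$, or \emph{virtual}, with weight $p$. Its \emph{weight} is the product of the weights of its steps. It remains to bound the expected total weight of marked linkages with fewer than $q$ isolated steps.

\subsection{Dense linkages are rare}

\begin{definition}[Fresh steps, runs, and independent sets]
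A step of a linkage is \emph{fresh} if it adds a vertex that has not appeared earlier in the linkage, and \emph{stale} otherwise. We write $f$ for the number of fresh steps. A \emph{run} is a maximal sequence of consecutive fresh steps within one segment.

A set $T$ of steps of a marked linkage is \emph{independent} if it can be listed so that each real step contains a vertex lying in no earlier real step of the list with the same color.
\end{definition}

By Lemma~\ref{lem:reveal}, the product of the weights in an independent set $T$ has expectation at most $(2/n)^{|T|}$.

\begin{lemma}\label{lem:skeleton}
Consider the marked linkages that have $r$ runs and an independent set $T$ with at most $r'$ stale steps and $|T|\ge f+e$. Their expected total weight is at most $n^{d+\Gamma-e}\,\ell^{O(r+r')}$.
\end{lemma}
\begin{proof}
The \emph{skeleton} of such a linkage records the initial face, the times of the fresh steps and of the steps in $T$, and these steps themselves with their marks. Fix $f$. There are at most $n^d$ initial faces and $4^L$ choices of times. A fresh step has at most $2kdn$ choices once its starting face is known. This face is already known unless the step begins a run, and in that case it has $\ell^{O(1)}$ choices. Each stale step of $T$ has $\ell^{O(1)}$ choices. So there are at most $n^{d+f}(8kd)^L\ell^{O(r+r')}$ skeletons.

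By~\eqref{eq:total}, the linkages with a given skeleton have total weight at most $(2kd)^L$ times the product of the weights in $T$. The expectation of this product is at most $2^Ln^{-f-e}$. Multiply these bounds and sum over $f\le L$.
\end{proof}

\begin{definition}[Sparse linkages]
A marked linkage is \emph{sparse} if it has fewer than $\chi+2m$ runs, and every independent set with at most $b$ stale steps has size less than $f+\chi$. Otherwise it is \emph{dense}.
\end{definition}

\begin{lemma}\label{lem:dense}
The dense linkages have expected total weight at most $n^d$.
\end{lemma}
\begin{proof}
Suppose there are $r\ge\chi+2m$ runs. At least $r-2m$ of them are followed by a stale step in the same segment. Such a step contains the vertex added just before it. That vertex lies in only one earlier step, which has a different color. So these stale steps and all the fresh steps form an independent set, listed in order of time. Apply Lemma~\ref{lem:skeleton} with $r'=r$ and $e=r-2m$, and sum the geometric series over $r$. The result is $n^{d+\Gamma-\chi+o(1)}$.

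For the other dense linkages, Lemma~\ref{lem:skeleton} with $r<\chi+2m$, $r'=b$, and $e=\chi$ gives the same bound. Since $\chi=\Gamma+1$, the lemma follows.
\end{proof}

\subsection{Sparse linkages mostly retrace themselves}

Fix a sparse marked linkage. Order its vertices by first appearance, starting with the initial face, and write $u^-$ for the predecessor of $u$. For a set $F$ containing the initial face, let $<_F$ be the order obtained by moving $F$ to the bottom.

Given an order, the \emph{top} of a step is the largest vertex it contains. In $<_F$, each $u\notin F$ is the top of the fresh step that adds it. We call this step $s(u)$. Listing steps by their tops shows the following.

\begin{fact}\label{fact:tops}
A set of steps is independent if, in some order on the vertices, no two of its real steps have both the same color and the same top.
\end{fact}

\begin{definition}[Overloaded vertices, skipped vertices, and peaks]
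The following notions refer to $<_F$.
\begin{itemize}
\item A vertex $u\notin F$ is \emph{overloaded} if it is the top of a step $s\ne s(u)$, where $s$ and $s(u)$ are not two real steps of the same color.
\item A vertex $u\notin F$ is \emph{skipped} if it is the top of a step that does not contain $u^-$.
\item Let $\sigma$ be the face between two consecutive steps of a segment. Let $x$ be the vertex dropped by the first step and $z$ the vertex added by the second. This position is a \emph{fall}, a \emph{rise}, or a \emph{peak}, according as the largest vertex of $\sigma\cup\{x,z\}$ is $x$, is $z$, or lies in $\sigma$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:order}
There is a set $F$ of size $O(1)$ for which there are $O(1)$ overloaded vertices, $O(1)$ peaks, and $O(1)$ skipped vertices.
\end{lemma}
\begin{proof}
\emph{Overloaded vertices.} Suppose $|F|+\chi\le b$. We claim that fewer than $|F|+\chi$ vertices are overloaded. Otherwise take all the steps $s(u)$ with $u\notin F$, of which there are at least $f-|F|$. Add one witnessing step for each of $|F|+\chi$ overloaded vertices. By Fact~\ref{fact:tops} this set is independent. It has size at least $f+\chi$ and at most $b$ stale steps, which contradicts sparsity.

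Let $F_0$ be the initial face. Let $F_{a+1}$ consist of $F_a$ and the vertices overloaded in $<_{F_a}$. By the claim and induction, $|F_a|+\chi\le2^a(d+\chi)\le b$ for $a\le d$. We take $F=F_d$, and the claim applies to it too.

\emph{Peaks.} Consider a position with $x,z\notin F$. Let $h_a$ be the number of vertices of $\sigma\setminus F_a$ that first appear later than both $x$ and $z$. The position is a peak in $<_{F_a}$ exactly when $h_a>0$. In that case the largest vertex of $\sigma$ is the top of two steps of different colors. It is therefore overloaded, and $h_{a+1}<h_a$. Since $h_0\le d$ and the $h_a$ do not increase, $h_d=0$. So every peak in $<_F$ has $x\in F$ or $z\in F$. A segment adds and drops each vertex at most once, so there are at most $4m|F|$ peaks.

\emph{Skipped vertices.} Call $u$ \emph{interior} if $u,u^-\notin F$ and $s(u)$ does not begin a run. All but $O(1)$ vertices are interior. For interior $u$, the steps $s(u^-)$ and $s(u)$ are consecutive in a segment. They have different colors, and both contain $u^-$.

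Suppose $2(|F|+\chi)$ interior vertices are skipped. Choose $|F|+\chi$ of them, no two consecutive. For each chosen $u$, pick a step $s'(u)$ with top $u$ that avoids $u^-$, and interchange $u$ and $u^-$ in the order. In the new order $s'(u)$ has top $u$, while $s(u)$ and $s(u^-)$ both have top $u^-$. Every other step $s(v)$ with $v\notin F$ still has top $v$. By Fact~\ref{fact:tops}, the steps $s(v)$ with $v\notin F$ and the steps $s'(u)$ together form an independent set. This again contradicts sparsity.
\end{proof}

Fix this $F$, and take all tops with respect to $<_F$. Call a vertex \emph{regular} if it is interior and is neither overloaded nor skipped. All but $O(1)$ vertices are regular. A step is \emph{falling} if it drops its top, and \emph{rising} if it adds its top.

\begin{definition}[Retracings]
A \emph{retracing} is a sequence of consecutive stale steps in one segment, all falling or all rising, whose tops are regular.
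\end{definition}

\begin{lemma}\label{lem:retrace}
The stale steps can be partitioned into $O(1)$ retracings and $O(1)$ single steps. Moreover, if the linkage has nonzero weight, every retracing has the following properties.
\begin{enumerate}
\item Its tops form an interval in the order of first appearance, and $s(u)$ is real for each top $u$.
\item All but $d$ of the vertices it touches are among its tops.
\item Given the Steiner systems, $F$, and the earlier steps, it is determined by its length, its direction, and its last face.
\end{enumerate}
\end{lemma}
\begin{proof}
A rise is never immediately followed by a fall. Indeed, after a rise the added vertex is larger than the vertex dropped with it, and it stays in the next face. So between peaks a segment has some falls followed by some rises. A step before a fall is falling, and a step after a rise is rising. By Lemma~\ref{lem:order}, the linkage therefore splits into $O(1)$ single steps and $O(1)$ sequences of falling or of rising steps.

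Tops are strictly monotone along each such sequence, so only $O(1)$ steps have a top that is not regular. Split these steps off, and also cut at the ends of the $O(1)$ runs. This gives the partition.

Now consider a falling retracing, and a step of it with top $u$. Since $u$ is not overloaded, this step and $s(u)$ are real and have the same color. Since $u$ is not skipped, the step contains $u^-$. Thus $u^-$ is the largest vertex of the next face, and it is the top of the next step of the retracing, if there is one. This proves~(1). Every vertex touched is either dropped, and so is a top, or lies in the last face. This proves~(2).

For~(3), each step is determined by its starting face. We find the largest vertex $u$ of that face, take the block through the face in the color of $s(u)$, and drop $u$. A rising retracing is a falling one read backwards from its last face. All its vertices appeared before it began, so the same arguments apply.
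\end{proof}

\subsection{The final count}

Call a vertex \emph{solitary} if it is added by a fresh step and every step containing it belongs to the run of that step. The absence of isolated steps restricts the colors that can be used near solitary vertices.

\begin{lemma}\label{lem:solitary}
Consider $h$ consecutive steps of a run, all of which add solitary vertices, in a linkage with fewer than $q$ isolated steps. Their pattern belongs to a set of size $\ell^{O(1)}(2d^2)^h$ that does not depend on the linkage.
\end{lemma}
\begin{proof}
Number the steps $1,\dots,h$, and fix their slots in one of $d^h$ ways. Let $x_a$ be the vertex dropped at step $a$. Let $\life(x)$ be the number of these steps that contain $x$. The slots determine when each vertex is added and dropped. For $a<h$, put
\[
c_a=\life(x_a)+\life(x_{a+1})-2\ge1 .
\]
The steps touch $h+d$ vertices, so $\sum_x(\life(x)-1)=(d+1)h-(h+d)=d(h-1)$. Hence $\sum_ac_a\le2d(h-1)$. By the AM--GM inequality, $\prod_ac_a\le(2d)^{h-1}$.

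For all but $2d+1$ values of $a$, we have $a<h$ and both $x_a$ and $x_{a+1}$ are added during these $h$ steps. They are then solitary, and step $a$ contains them both. The only later step containing either is step $a+1$, which has a different color. So either step $a$ is isolated, or it has the color of an earlier step containing $x_a$ or $x_{a+1}$. There are at most $c_a$ such earlier steps.

Thus, once we specify which steps are isolated, there are at most $k^{q+2d+1}(2d)^{h-1}$ color sequences. The isolated steps can be specified in $\ell^{O(1)}$ ways.
\end{proof}

\begin{lemma}\label{lem:sparse}
For every choice of $S_1,\dots,S_k$, the sparse linkages with fewer than $q$ isolated steps have total weight at most $n^d\ell^{O(1)}D^{L/2}$.
\end{lemma}
\begin{proof}
Take such a linkage of nonzero weight, and partition its stale steps as in Lemma~\ref{lem:retrace}. Call a vertex \emph{shared} if it is a top of one of the retracings. The shared vertices form $O(1)$ intervals in the order of first appearance, and there are at most $L-f$ of them.

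Only $O(1)$ vertices are neither shared nor solitary. Indeed, such a vertex lies in the initial face, in the starting face of a run, in one of the single stale steps, or among the $d$ exceptional vertices of a retracing. So the fresh steps split into $O(1)$ pieces, each contained in a run and each of one of three kinds:
\begin{itemize}
\item a single step;
\item a \emph{shared piece}, whose steps add shared vertices and are therefore real;
\item a \emph{solitary piece}, whose steps add solitary vertices.
\end{itemize}
Let $f_1$ and $f_2$ be the total lengths of the solitary and shared pieces. Since $f_1+f_2\le f$ and $f_2\le L-f$, we have
\begin{equation}\label{eq:budget}
f_1+2f_2\le L .
\end{equation}

The \emph{plan} of the linkage records the times and kinds of all pieces, the times, directions, and last faces of the retracings, the single stale steps with their marks, and the set $F$. Vertices are recorded by their rank in the order of first appearance. There are $\ell^{O(1)}$ plans. Fix a plan and an initial face, and sum the weights in order of time.

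A stale step is determined by the past, by Lemma~\ref{lem:retrace}(3), and has weight at most $1$. A single fresh step has total weight at most $2kd$. A shared piece of length $h$ is determined by its pattern, so it has total weight at most $2D^h$. A solitary piece of length $h$ has $2^h$ markings and, by Lemma~\ref{lem:solitary}, at most $\ell^{O(1)}(2d^2)^h$ patterns. Given these, its total weight is at most $1$: a real step has one choice of added vertex, and a virtual step has $n-d$ choices of weight $p$ each.

The total for this plan and initial face is therefore at most $\ell^{O(1)}(4d^2)^{f_1}D^{f_2}$. Since $4d^2\le\sqrt D$, inequality~\eqref{eq:budget} bounds this by $\ell^{O(1)}D^{L/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centered}]
By Lemmas~\ref{lem:isolated}, \ref{lem:dense}, and~\ref{lem:sparse}, the right side of~\eqref{eq:trace} is at most $n^d\ell^{O(1)}D^{mt}$. Hence
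\[
\Pr\bigl[\|\hW_t^c\|>n^\eta D^{t/2}\bigr]\le n^{d-2m\eta}\,\ell^{O(1)}\le1/n .
\]
There are only $O(\ell)$ pairs $(t,c)$, and the case $t=0$ is trivial.
\end{proof}

\section{The spectrum of random Steiner complexes}

We can now assemble the proofs of the two main theorems.

\subsection{Undoing the centering}

One more estimate is needed. It says that few of the walks starting at the faces around a given $(d-1)$-set reach a given vertex.

\begin{lemma}\label{lem:returns}
Whp the following holds for every $(d-1)$-set $\omega$, every vertex $y\notin\omega$, and every pattern of length at most $\ell$. There are at most $\sqrt n$ vertices $x\notin\omega$ such that the present walk following the pattern from $\omega+x$, with $x$ in the last slot, adds $y$.
\end{lemma}
\begin{proof}
Fix $\omega$, $y$, and the pattern. Let $\theta$ be the fraction of vertices $x\notin\omega$ with this property. Declare the vertices of $\omega+y$ seen, and perform $4d$ trials. In each trial, pick $x\notin\omega$ uniformly at random. If $x$ has been seen, the trial succeeds. Otherwise follow the pattern from $\omega+x$, and stop with success at the first hit.

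All queries are blind, so each trial succeeds with conditional probability $O(\ell^2/n)$. A trial certainly succeeds if its $x$ has the property. Hence $\E\,\theta^{4d}=O(\ell^2/n)^{4d}$, and $\Pr[\theta>n^{-1/2}]\le n^{-2d+o(1)}$. There are at most $n^{d+1/10}$ choices of $\omega$, $y$, and the pattern.
\end{proof}

\begin{theorem}\label{thm:nomadic}
For every $\eta>0$, whp $N_\ell$ has norm at most $n^\eta D^{\ell/2}$ on $Z$.
\end{theorem}
\begin{proof}
For a walk with steps $s_1,\dots,s_\ell$, we have the identity
\[
\prod_a\one_{s_a}=\prod_a(\one_{s_a}-p)+\sum_{t=1}^\ell\ \prod_{a<t}(\one_{s_a}-p)\cdot p\cdot\prod_{a>t}\one_{s_a}.
\]
Sum it, with signs, over all simple walks. In the $t$th term, enlarge the sum to all nomadic walks whose parts before and after $s_t$ are simple. Let $E_t$ be the contribution of the walks added in this way. Writing $c$ for the color of $s_t$, we obtain
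\begin{equation}\label{eq:telescope}
W_\ell=\hW_\ell+\sum_{t=1}^\ell\Bigl(\sum_{c=1}^k\hW_{t-1}^c\,\bar A\,W_{\ell-t}^c-E_t\Bigr).
\end{equation}

We claim that whp $\|E_t\|\le1$ for all $t$. By~\eqref{eq:total}, the absolute column sums of $E_t$ are at most $(2kd)^\ell\le n^{1/10}$. For a row sum, fix the part before $s_t$, the color and dropped vertex of $s_t$, and the pattern of the part after $s_t$. These choices have total weight at most $(2kd)^\ell$. What remains is the vertex $x$ added by $s_t$, and each choice has weight $p$.

The whole walk is not simple. So either $x$ or a vertex added after $s_t$ is among the at most $\ell+d$ vertices of the first part. By Lemma~\ref{lem:returns}, this leaves at most $(\ell+d)(1+\sqrt n)$ choices of $x$. The row sums are therefore at most $n^{-1/4}$, which proves the claim.

Now let $g\in Z$ be a unit vector. Since $N_h^cg\in Z$, equation~\eqref{eq:mean} and Proposition~\ref{prop:unclean} give, for $h\le\ell$,
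\[
\|\bar AW_h^cg\|\le\|\bar AN_h^cg\|+\|N_h^c-W_h^c\|\le dp\,(kd)^\ell+O(\ell^4)D^{h/2}=O(\ell^4)D^{h/2}.
\]
Insert this in~\eqref{eq:telescope}, and apply Theorem~\ref{thm:centered} with $\eta/2$ in place of $\eta$. We get $\|W_\ell g\|=O(\ell^5)\,n^{\eta/2}D^{\ell/2}$. One more use of Proposition~\ref{prop:unclean} gives the same bound for $\|N_\ell g\|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:nomadic} and Lemma~\ref{lem:confine}, whp every nontrivial eigenvalue is within $\eps$ of $\calI_{d,k}$. Lemma~\ref{lem:bulk} gives the reverse inclusion. None of the estimates depends on the systems $S_i^0$.
\end{proof}

\subsection{Outliers in small degree}\label{sec:outlier}

\begin{proof}[Proof of Theorem~\ref{thm:outlier}]
Let $J$ be the number of blocks in $S_1\cap\dots\cap S_{d+1}$. Then $\E J=\binom n{d+1}p^{d+1}\to1/(d+1)!$, and Lemma~\ref{lem:reveal} gives $\E J^2=O(1)$. So $J>0$ with probability bounded away from $0$.

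Fix a large constant $R$. For a block $\tau$ counted by $J$, an \emph{outgoing walk} is a present nomadic walk that starts at a face of $\tau$ and whose first color exceeds $d+1$. By~\eqref{eq:hit}, conditionally on $\tau$ being counted, the probability that some outgoing walk of length at most $2R$ adds a vertex of $\tau$ is $o(1)$. Since $\E J=O(1)$, whp this happens for no such $\tau$.

In that case the outgoing walks of length at most $R$ end at distinct faces, none contained in $\tau$. To see this, suppose two of them had the same endpoint. Delete their common final part, run one forwards and the other backwards, and merge the two steps at the junction if they have the same color. This gives an outgoing walk that returns to a face of $\tau$.

Let $\mu=d^2$. Put $g=\partial\tau$ on the faces of $\tau$, which we say have depth $0$. If $\sigma$ is the endpoint of an outgoing walk $\gamma$ of length $h\le R$ from $\sigma_0$, say that $\sigma$ has depth $h$, and put
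\[
g(\sigma)=\mu^{-h}\sgn(\gamma)\,\partial\tau(\sigma_0).
\]
Put $g=0$ elsewhere. At a face of depth $1\le h<R$, we have $Ag=(\mu+d-1+D/\mu)\,g$. The three terms come from its parent, the other $d-1$ faces of the block through which it was reached, and its $D$ children. At depth $0$, we have $Ag=\bigl(d(d+1)+d(k-d-1)/\mu\bigr)g$. Both factors equal
\[
\nu=d-1+d^2+\frac{k-1}d .
\]

The squared mass of $g$ at depth $h$ is $O((D/\mu^2)^h)$, and $D<\mu^2$ because $k\le d^3$. The vector $(A-\nu\,\Id)g$ vanishes at depths below $R$, and elsewhere it depends only on the values of $g$ at depths $R-1$ and $R$. So its norm is at most $\eps\|g\|$ for large $R$. Hence $\Delta(X)$ has an eigenvalue within $\eps$ of $k+\nu$. Finally, $d^2+(k-1)/d>2\sqrt D$ by the AM--GM inequality, since $k-1\ne d^3$.
\end{proof}

\end{document}
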